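\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Length}{\operatorname{Length}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\title[Minimal surfaces bisecting the horizon]{Complete minimal surfaces bisecting the horizon of an asymptotically flat $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an asymptotically flat $3$-manifold bounded by a connected outermost horizon, any two points lie on a properly embedded free boundary minimal annulus that cuts the horizon into two disks of equal area. If the horizon has two or three components, one minimal surface bisects them all. No symmetry, curvature condition or non-degeneracy is assumed.
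\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Minimal surfaces have been a basic tool in the study of asymptotically flat $3$-manifolds since the proof of the positive mass theorem. The manifolds of most interest in relativity have a horizon, and complete minimal surfaces that reach the horizon have been hard to find. The Schwarzschild manifold contains the planes through the origin and other rotational examples. In its double, Choe, Lee and Yeon \cite{CLY} constructed examples of every genus. All of these come from symmetries of the metric. The general existence theorems of Chodosh--Ketover \cite{CK} and Mazet--Rosenberg \cite{MR} need no symmetry, but they assume that there is no horizon.

We show that the planes through the origin have counterparts in every metric. The result is a ham sandwich theorem for minimal surfaces:
\begin{mainthm}[Theorem \ref{main}]
Let $(M,g)$ be an asymptotically flat $3$-manifold with horizon boundary. Suppose that $\partial M$ has $k$ components, $1\leq k\leq3$. Then any $3-k$ points of $M$ lie on a connected, properly embedded free boundary minimal surface $\Sigma$ of genus zero, with one end and quadratic area growth, which cuts each component of $\partial M$ into two disks of equal area.
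\end{mainthm}
Chodosh and Ketover conjectured that an asymptotically flat $3$-manifold with minimal boundary contains an unbounded minimal surface with possibly empty free boundary. For outermost horizons with at most three components, the Main Theorem proves a strong form of this conjecture: the free boundary is non-empty, and the topology and position of the surface are prescribed.

The difficulty is that minimal surfaces of fixed topology can wrap around the horizon any number of times, so degree theory has no compactness to start from. Our key observation is that \emph{a surface of bounded topology cannot both wrap the horizon many times and bisect it}. Bisection is an odd condition, so it can be imposed within a mod $2$ degree argument. We compute the degree by deforming the metric to one with a reflection symmetry.

Section \ref{pre} reviews earlier work and collects the results that we quote. In Section \ref{sec3} we study metrics with horizon boundary and deform them to symmetric ones. Section \ref{sec4} contains the area estimate and a compactness theorem, both valid in every genus. The degree argument is given in Section \ref{sec5}, and the complete surfaces are obtained in Section \ref{sec6}.

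\section{Preliminaries}\label{pre}
\subsection{Historical remarks}
Schoen and Yau \cite{SY} proved the positive mass theorem by ruling out certain stable minimal surfaces. Their non-existence theorem was extended in \cite{C,CCE}, and an obstruction to perturbing the catenoid was found in \cite{CaM}. Unstable surfaces are more plentiful. If an asymptotically flat $3$-manifold contains no closed minimal surface, then a properly embedded minimal plane passes through any point \cite{CK}, and in fact through any three points \cite{MR}. The latter result is the case $k=0$ of the statement above.

Both proofs use White's degree theory \cite{W89}, and both take their area bound from his isoperimetric inequality \cite{W09}. That inequality fails once a closed minimal surface is present, and for this reason the absence of such surfaces is described in \cite{CK} as seemingly essential to the argument. The conjecture stated there was modelled on the Schwarzschild planes. Montezuma \cite{Mo} computed the index of these planes, and Barbosa and Moya \cite{BM} found further rotational free boundary examples. Compactness and degree theory for free boundary minimal surfaces were developed in \cite{FL,MNS} under non-negative Ricci curvature and strictly convex boundary. Neither hypothesis is available here.

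\subsection{Manifolds with horizon boundary}
Let $(M,g)$ be a smooth, connected, complete $3$-manifold with compact boundary. As in \cite{CK}, we call it \emph{asymptotically flat} if, outside a compact set, it is the exterior of a ball in $\R^3$ with
\begin{align*}
g=g_{\R^3}+b,\qquad |b|+|x||Db|+|x|^2|D^2b|\to0\quad\text{as }|x|\to\infty.
\end{align*}
It has \emph{horizon boundary} if $\partial M$ is minimal and the interior of $M$ contains no closed immersed minimal surface. In that case $M$ is diffeomorphic to $\R^3$ with finitely many open balls removed (\cite{MSY}, \cite[Lemma 4.1]{HI}).

Until Section \ref{sec6} we work on a closed $3$-ball with $k\geq1$ open balls removed, denoted by $N$. Its outer boundary sphere is $S$, and its inner boundary is $H=H_1\cup\dots\cup H_k$. Let $\widetilde N$ be obtained by gluing back the union $\Omega$ of the closed balls and adding an open collar along $S$. Metrics on $N$ are extended smoothly to $\widetilde N$.

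A metric on $N$ is \emph{admissible} if $H$ is minimal, $S$ is strictly mean convex, and the interior of $N$ contains no closed minimal surface. A \emph{free boundary surface} in $N$ is a compact connected embedded minimal surface $\Sigma$, with $\partial\Sigma=\Sigma\cap\partial N$, which meets $H$ orthogonally and meets $S$ in one closed curve. Since $N$ is simply connected, $\Sigma$ separates it. We write $A$ for the second fundamental form and $\nu$ for a unit normal.

A function $u$ is \emph{$2$-convex} at a point if $\tr_\Pi D^2u>0$ for every tangent $2$-plane $\Pi$ there. A relatively closed subset $Z$ of an open set is a \emph{$(2,0)$-set} if no smooth function $u$ is $2$-convex at a local maximum of $u|_Z$. Properly embedded minimal surfaces are $(2,0)$-sets, and so are limits of $(2,0)$-sets \cite{W16}. We use the following known results.
\begin{itemize}
\item[(F1)] Let $g_n\to g$ smoothly, and let $V_n$ be $g_n$-minimal $2$-varifolds with locally uniformly bounded boundary measures. The points at which their areas are not locally bounded form a $(2,0)$-set \cite{W16}.
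\item[(F2)] Under the level set flow, a compact $3$-dimensional region $K$ with strictly mean convex boundary shrinks to a set $K_\infty$ whose boundary is a closed embedded minimal surface, possibly empty \cite[Theorem 11.1]{W00}. A compact $(2,0)$-set in $K$ is a static weak set flow \cite{HW}, and hence lies in $K_\infty$.
\item[(F3)] Small $\int|A|^2$ implies a pointwise curvature bound. Embedded minimal surfaces with bounded area and bounded $\int|A|^2$ subconverge smoothly, with finite multiplicity, away from finitely many points, and the limit extends smoothly over these points. These local statements hold in the interior \cite{CS}, along smoothly converging boundary curves in a strictly mean convex boundary \cite{W87}, and along a free boundary \cite{FL}.
\item[(F4)] In a compact domain with piecewise smooth, weakly mean convex boundary and interior angles less than $\pi$, a null-homologous system of boundary curves bounds an embedded least area surface. This surface is minimal and stable, and a component which touches a face at an interior point lies in that face \cite{MY,HM}. A two-sided stable minimal surface satisfies $|A|\leq C/\rho$ at distance $\rho\leq1$ from its boundary \cite{S}.
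\end{itemize}

\section{Geometric properties of admissible metrics}\label{sec3}
\begin{lemma}\label{barrier}
Let $g$ be admissible. If $Z\subset N\setminus H$ is a $(2,0)$-set in $\widetilde N\setminus\Omega$, then $Z$ is empty.
\end{lemma}
\begin{proof}
Since $H$ is minimal, $Z\cup\Omega$ is a compact $(2,0)$-set in $\widetilde N$. Apply (F2) to $K=N\cup\Omega$. Then $Z\cup\Omega\subset K_\infty$, so $\partial K_\infty$ is a closed minimal surface in $N$. Admissibility and the maximum principle give $\partial K_\infty\subset H$. Hence $K_\infty=\Omega$.
\end{proof}

In the next two lemmas, $g_n\to g$ smoothly, all these metrics are admissible, and $\Sigma_n$ is a free boundary surface in $(N,g_n)$.

\begin{lemma}\label{away}
For each compact $K\subset N\setminus H$ there is $C_K$ such that
\[
\Area(\Sigma_n\cap K)\leq C_K\Length(\Sigma_n\cap S).
\]
\end{lemma}
\begin{proof}
Divide the varifold of $\Sigma_n$ by $\Length(\Sigma_n\cap S)$. By (F1) and Lemma \ref{barrier}, the resulting varifolds have locally bounded area in $\widetilde N\setminus\Omega$.
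\end{proof}

\begin{lemma}\label{collar}
For large $n$ there are collar coordinates $H\times[0,t_0]$, converging smoothly as $n\to\infty$, with the following properties.
\begin{enumerate}
\item $g_n=\varphi^2dt^2+\bar g_t$, and the leaves with $t>0$ have positive mean curvature with respect to $\partial_t$.
\item Let $s=\varphi|\nabla^{\Sigma_n}t|\in[0,1]$ be the tilt of $\Sigma_n$. If $\Length(\Sigma_n\cap S)$ is bounded, then
\begin{align}\label{tilt}
\int_{\Sigma_n\cap\{t<t_0\}}s^2+\Length(\Sigma_n\cap H)\leq C.
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
For an admissible metric, no graph over $H_i$ in the interior of $N$ has negative mean curvature. Otherwise we could minimize area in its homology class in the region outside it. This class is not generated by the other $H_j$, so we would obtain a closed minimal surface in the interior. In particular $H_i$ is stable.

Let $\psi>0$ be the first eigenfunction of the Jacobi operator of $H_i$ for $g$. This operator is invertible on $\psi^\perp$. For small $t$ and large $n$, the implicit function theorem gives $v\perp\psi$ and $\mu\in\R$ such that the graph of $t\psi+v$ has $g_n$-mean curvature $\mu\psi$. These graphs foliate a collar of uniform size, starting from $H_i$. For $t>0$, admissibility excludes $\mu=0$, and the first paragraph excludes $\mu<0$. Following the normal trajectories gives (1).

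The Lie derivative of $g_n$ along $\partial_t$ has no mixed terms. Its trace on $T\Sigma_n$ therefore differs by $O(s^2)$ from its trace on the leaf, which is non-negative. Hence $\Div_{\Sigma_n}(e^{\beta t}\partial_t)\geq s^2$ for a large constant $\beta$. Cut this field off in $\{t_0/2\leq t\leq t_0\}$, where the area is bounded by Lemma \ref{away}. The boundary term in the first variation formula is $-\int_{\Sigma_n\cap H}\varphi$, and (2) follows.
\end{proof}

Fix an identification of $S$ with the unit sphere in $\R^3$.

\begin{prop}\label{path}
Every admissible metric $g$ is the initial point of a smooth path $g_\lambda$, $0\leq\lambda\leq1$, of admissible metrics such that $g_1$ is invariant under an involution $\iota$ with the following properties. Its restriction to $S$ is the reflection $y_3\mapsto-y_3$. Its fixed point set $P$ is a connected surface of genus zero with one boundary curve on each component of $\partial N$, and $\iota$ exchanges the two sides of $P$.
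\end{prop}
\begin{proof}
\emph{Step 1: a Morse function.} Take the collar of Lemma \ref{collar} for $g$. Given a small $\delta>0$, choose $\beta$ so that $e^{\beta t}$ is $2$-convex on $\{\delta\leq t\leq t_0\}$. Let $\mathcal K_\delta$ be the convex cone of smooth functions on $N$ that equal a positive multiple of $e^{\beta t}$ on $\{t\leq\delta\}$. We claim that, for some $\delta$, a member of $\mathcal K_\delta$ is $2$-convex on $N\setminus\{t<\delta\}$.

If not, the Hahn--Banach theorem gives probability measures $V_\delta$ on the bundle of $2$-planes over $N\setminus\{t<\delta\}$ with
\begin{align}\label{HB}
\int\tr_\Pi D^2u\,dV_\delta\leq0\qquad\text{for all }u\in\mathcal K_\delta.
\end{align}
The integral must then vanish for functions that are zero on $\{t\leq\delta\}$. It follows that the projection $Z_\delta\subset N$ of the support of $V_\delta$ is a $(2,0)$-set away from $\{t\leq\delta\}$. Indeed, suppose that $u$ is $2$-convex at a local maximum of $u|_{Z_\delta}$, which we may take to be strict. Compose $u$ with a convex non-decreasing function which becomes positive just below the maximum value, and cut off. This gives a test function with positive integral.

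By Lemma \ref{barrier}, every limit of $Z_\delta$ as $\delta\to0$ lies in $H$. Thus $Z_\delta\subset\{t<t_0/2\}$ for small $\delta$. A function equal to $e^{\beta t}$ there contradicts \eqref{HB}, and the claim is proved.

Let $u$ be the function just found, and let $d$ be the distance to $S$. For large $\beta'$, the function $e^{-\beta'd}$ is $2$-convex near $S$. Near $S$, replace $u$ by a regularized maximum of $u$ and $1+\max u+\beta''(e^{-\beta'd}-1)$, with $\beta''$ large. This preserves $2$-convexity. After a small perturbation and a reparametrization in $\{t\leq\delta\}$, we obtain a function $f$ such that:
\begin{itemize}
\item[-] $f-t^2$ is constant near $H$, and $S$ is a regular level on which $f$ is maximal;
\item[-] on $N\setminus H$, $f$ is a Morse function with distinct critical values, and it is $2$-convex at its critical points;
\item[-] the levels of $f$ are strictly mean convex at all regular points.
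\end{itemize}

\emph{Step 2: the involution.} The critical points in $N\setminus H$ have index $0$ or $1$. The last level is a sphere, so all components of regular levels are spheres, and each $1$-handle joins two different ones. We construct $\iota$, preserving $f$, from the bottom up. On each level sphere it will be conjugate to a reflection.

Near $H_i$, take a reflection that is independent of $t$. At each critical point choose Morse coordinates, in which $f=\text{const}+x_1^2+x_2^2\pm x_3^2$, with axes $g$-orthogonal at that point. There we use $x_1\mapsto-x_1$. Between critical levels, transport $\iota$ by a gradient-like flow which is standard in these charts. We are free to conjugate $\iota$ by an isotopy of the level along the way. Just below a critical point of index $1$, we use this freedom to make $\iota$ agree with $x_1\mapsto-x_1$ on the two attaching disks. This is possible because the disks lie in different spheres. Then $\iota$ extends over the handle. A last isotopy makes $\iota|_S$ standard.

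The fixed point set is made of disks and $k$ annuli, joined by bands in the pattern of a tree. It therefore has the stated topology.

\emph{Step 3: the metrics.} The metrics $(1-\frac\lambda2)g+\frac\lambda2\iota^*g$ agree with $g$ at the isolated critical points of $f$. Multiply them by conformal factors, equal to $1$ outside a thin collar of $H$, whose normal derivatives make $H$ minimal. We take the factor to be $1$ at $\lambda=0$ and $\iota$-invariant at $\lambda=1$. Call the result $g'_\lambda$.

The levels of $f$ have $g'_\lambda$-mean curvature at least $-C|\nabla f|$. Indeed, they are mean convex near the isolated critical points, and near $H$ their mean curvature is $O(t)$. For large $\beta$, they are therefore strictly mean convex for $e^{2\beta f}g'_\lambda$. Moreover, $H$ remains minimal and $f$ remains $2$-convex at its isolated critical points. Maximizing $f$ on a closed minimal surface shows that these metrics are admissible. For the same reason $e^{2bf}g$ is admissible for $0\leq b\leq\beta$. We join the two paths.
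\end{proof}

\begin{rmk}\normalfont
The relation between mean convex Morse functions and the absence of closed minimal surfaces is due to Gromov \cite{G}. The duality argument in Step 1 is in the style of Harvey and Lawson \cite{HL}.
\end{rmk}

\section{An area estimate}\label{sec4}
Throughout this section, $g_n\to g$ are admissible metrics and $\Sigma_n$ is a free boundary surface in $(N,g_n)$. We assume that the genus and the number of boundary curves of $\Sigma_n$ are bounded, and that $\Sigma_n\cap S$ converges smoothly to an embedded curve. The geodesic curvature of the free boundary is bounded by the second fundamental form of $H$. Thus \eqref{tilt} and the Gauss--Bonnet theorem give
\begin{align}\label{GB}
\int_{\Sigma_n}|A|^2\leq C\left(1+\Area(\Sigma_n)\right).
\end{align}

\begin{prop}\label{areaest}
Suppose that, for some $d>0$ and all $n$, each $H_i$ contains a boundary curve of $\Sigma_n$ of diameter at least $d$. Then $\Area(\Sigma_n)$ is bounded.
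\end{prop}

Suppose that $a_n=\Area(\Sigma_n)\to\infty$. We will separate the lowest sheets of $\Sigma_n$ from the others, over larger and larger disks, until boundedly many sheets remain over a disk of fixed size. The constants $c,C>0$ below are independent of $n$ and of the scale $r$, and we write $\Sigma=\Sigma_n$.

By Lemma \ref{away}, we may assume that the collar of $H_1$ contains area at least $ca_n$. Identify $H_1$ with the round sphere $\Sph^2$, and let $D_r(x)$ denote its open geodesic disks. Let $\pi:\Sph^2\times[0,t_0)\to\Sph^2$ be the projection. For $G\subset\Sigma$ and $D\subset\Sph^2$, put $G|D=G\cap\pi^{-1}(D)$. The words \emph{above} and \emph{below} refer to points of one fibre of $\pi$.

Fix a small $\epsilon$ and a large $L$, depending only on the metrics. Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. We count sheets with the weight
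\[
\vartheta=\chi(s^2/\epsilon^2)\,\chi(t/t_0).
\]
Its support is compact and disjoint from $\partial\Sigma$, and $\pi|_\Sigma$ is a local diffeomorphism near it. Differentiating $s^2=1-\langle\nu,\varphi^{-1}\partial_t\rangle^2$, and using \eqref{tilt} and Lemma \ref{away}, we find
\begin{align}\label{weight}
|\nabla\vartheta|\leq Cs(1+|A|),\qquad \Area\left(\{\vartheta<1\}|\Sph^2\right)\leq C.
\end{align}

A \emph{lower part} over $D$ is a union $G$ of components of $\Sigma|D$ which contains $\partial\Sigma|D$ and which contains every point of $\Sigma$ below one of its points. For example, $\Sigma|D$ is a lower part. Define
\[
m_G(y)=\sum_{q\in G,\ \pi(q)=y}\vartheta(q),\qquad e_G(y)=\sum_{q\in G,\ \pi(q)=y}|\nabla\vartheta(q)|,\qquad E(G)=\int_G(1+|A|^2).
\]
The function $m_G$ is smooth, and we denote its mean over $D$ by $\overline m_G$. By \eqref{tilt}, \eqref{weight} and the Cauchy--Schwarz inequality,
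\begin{align}\label{mult}
|\nabla m_G|\leq Ce_G,\qquad\int_De_G\leq CE(G)^{1/2},\qquad\int_Dm_G\geq c\Area(G)-C.
\end{align}

Choose $\ell$ so that the complete bipartite graph $K_{3,\ell}$ embeds in none of the $\Sigma_n$. By Euler's formula, $\ell=4h+3$ works if the genus is at most $h$. Put $p=8\ell+52$. We say that $\Sigma$ has property $\mathcal P(r)$ if, with $\Lambda=r^{-p}$, there are
\begin{itemize}
\item[-] at most $\ell$ \emph{exceptional disks} of radius $4Lr$, and
\item[-] at most $r^{-3}$ disks $D$ with radii in $[r,2r]$, each carrying a lower part $G$ with
\[
\overline m_G\geq r\Lambda,\qquad E(G)\leq\Lambda/r,
\]
\end{itemize}
such that $D_{r/2}(y)$ lies in one of the disks $D$ whenever $y$ is outside the exceptional disks.

\begin{lemma}\label{step}
There is $r_0>0$, independent of $n$, such that $\mathcal P(r^{3/2})$ implies $\mathcal P(r)$ for all $r\leq r_0$.
\end{lemma}
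\begin{proof}
Let $r'=r^{3/2}$ and $\Lambda=r^{-p}$. Summing over the pairs $(D,G)$ given by $\mathcal P(r')$, set
\[
e=\sum\mathbf 1_D\left(e_G+\frac{|m_G-\overline m_G|}{r'}\right).
\]
By \eqref{mult} and the Poincar\'e inequality, $\int_{\Sph^2}e\leq Cr^{-21/4}\Lambda^{3/4}$.

\emph{Step 1: a family of paths.} Let $\mathcal B$ be the union of the exceptional disks of $\mathcal P(r')$, enlarged to radius $5Lr'\ll r$. Take a maximal $r/2$-separated net in $\Sph^2$. For each net point $x$, choose two circles about $x$, with radii $r_1\in[r,2r]$ and $r_2\in[3r,4r]$, which miss $\mathcal B$. Choose $y_x$ on the inner circle so that the radial segment from $y_x$ to $\partial D_{(L+1)r}(x)$ misses $\mathcal B$. Let $\gamma_x$ be the path which starts at $y_x$, goes around the inner circle, follows the segment to the outer circle, and goes around that.

For any $\ell$ net points $x_1,\dots,x_\ell$ at mutual distances at least $3Lr$, choose an embedded star with $\ell$ legs and length at most $C$ which misses $\mathcal B$. We require that its $i$-th leg meet $\bigcup_jD_{Lr}(x_j)$ only in a terminal radial segment ending at $y_{x_i}$.

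The total length of all these paths is at most $Cr^{-2\ell}$. Rotate the net and the paths together by an angle less than $r^2$. The paths still miss the exceptional disks, and these rotations have Haar measure at least $cr^6$. Average over them, using the coarea formula, \eqref{weight} and the value of $p$. We find a rotation for which
\begin{align}\label{generic}
\sum_\gamma\int_\gamma e\leq r\Lambda,\qquad \Length\left(\{\vartheta<1\}|\partial D_{r_j}(x)\right)\leq r^2\Lambda
\end{align}
for all $x$ and $j=1,2$. By Sard's theorem, we may also assume that $\pi|_\Sigma$ is transverse to the circles and to the points $y_x$.

\emph{Step 2: lifting the paths.} If $\vartheta(q)>0$, let the \emph{rank} $\varrho(q)$ be the sum of $\vartheta$ over the points strictly below $q$. Since $\Sigma$ is embedded, $\varrho$ is smooth on $\{\vartheta>0\}$. A \emph{lift} of a path is a continuous path over it in $\{\vartheta>0\}$. Let $\gamma$ be one of the $\gamma_x$, or a leg of a star followed by the corresponding $\gamma_x$. Consider the points of rank at most $4\Lambda$ over its initial point. We claim:
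\begin{itemize}
\item[(a)] along the maximal lift from such a point, the rank changes by at most $Cr\Lambda$;
\item[(b)] the points from which $\gamma$ does not lift completely have total weight at most $Cr\Lambda$.
\end{itemize}

Given $y\in\gamma$, choose $(D,G)$ with $D_{r'/2}(y)\subset D$. Integrating along a subarc of length $r'/2$ through $y$ gives $|m_G(y)-\overline m_G|\leq C\int_\gamma e$. Since $\overline m_G\geq(r\Lambda)^{3/2}$, we get
\begin{align}\label{many}
m_G(y)\geq10\Lambda.
\end{align}
A point over $y$ which is not in $G$ lies above all points of $G$ in that fibre, so its rank is at least $10\Lambda$. Thus a point of smaller rank lies in $G$, together with everything below it. Consequently $|\varrho'|\leq Ce$ along a lift as long as $\varrho<10\Lambda$, and (a) follows from \eqref{generic}. A lift can stop only when $\vartheta$ drops to zero. Different lifts occupy different points at each time, so the sum of the variations of $\vartheta$ along them is at most $C\int_\gamma e$. This proves (b).

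\emph{Step 3: the use of the genus.} Let $Q_x$ be the set of points over $y_x$, with rank in $[\Lambda,4\Lambda]$, from which $\gamma_x$ lifts. Call $x$ \emph{bad} if $Q_x$ meets at most $r^{-3}$ components of $\Sigma|D_{Lr}(x)$.

Suppose that $x_1,\dots,x_\ell$ are bad and at mutual distances at least $3Lr$. By \eqref{many}, the points with rank in $[2\Lambda,3\Lambda]$ over the centre of their star have total weight at least $\Lambda-1$. By (a) and (b), at least $\Lambda/2$ disjoint lifts of the star have their $i$-th endpoint in $Q_{x_i}$ for every $i$. Since $\Lambda/2>2r^{-3\ell}$, three of these lifts end, for every $i$, in one and the same component of $\Sigma|D_{Lr}(x_i)$. These $\ell$ components, and the parts of the three lifts outside the cylinders $\pi^{-1}(D_{Lr}(x_i))$, give an embedding of $K_{3,\ell}$ in $\Sigma$. This is impossible.

Hence fewer than $\ell$ disks of radius $3Lr$ cover the bad points. The concentric disks of radius $4Lr$ will be the exceptional disks of $\mathcal P(r)$. It remains to find a suitable lower part over $D_{r_1}(x)$ when $x$ is not bad.

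\emph{Step 4: a separating graph.} A component of $\Sigma|D_{Lr}(x)$ that meets $H$ over $D_{Lr/2}(x)$ contains a whole boundary curve or a boundary arc of length at least $cr$. By \eqref{tilt}, there are at most $C/r$ such components. Among the remaining ones we can therefore find two which contain points $q,q'\in Q_x$ at distance at most $r^2$.

Let $B\subset\widetilde N$ be a geodesic ball about $q$, with generic radius comparable to $Lr$, such that $\overline B\cap N\subset\pi^{-1}(D_{Lr/2}(x))$. The component $K$ of $\Sigma\cap\overline B$ through $q$ has its boundary in $\partial B$ and does not contain $q'$. The vertical segment $[q,q']$ contains consecutive points $q_1\in K$ and $q_2\in\Sigma\setminus K$ of $\Sigma$. Let $W$ be the component of $(B\cap N)\setminus\Sigma$ that contains the open segment $(q_1,q_2)$. By (F4), $\partial K$ bounds a least area surface $T$ in $\overline W$.

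The surface $T$ meets $[q_1,q_2]$. To see this, prolong the segment slightly at both ends. Continue from each end to $\partial B$ along the side of $\Sigma$ opposite to $W$, and close the path outside $B$. The resulting loop crosses $K$ exactly once, so it must meet $T$. It meets $\overline W$ only in $[q_1,q_2]$.

Let $q_0\in T\cap[q_1,q_2]$. Use $t$ and normal coordinates of $\Sph^2$ at $x$. By (F4), the intrinsic disk $T_0\subset T$ of radius $\sqrt Lr$ about $q_0$ is a graph over its tangent plane at $q_0$, with gradient at most $C/\sqrt L$. It is disjoint from $H$, and it is either disjoint from $\Sigma$ or contained in $\Sigma$.

The lift of $\gamma_x$ from $q$ stays within $C\epsilon r$ of the height $t(q_0)$. It goes around a circle of radius at least $3r$, whereas $\pi(q_0)$ is within $2r$ of the centre. Suppose that the tangent plane at $q_0$ had slope at least $1$. For small $\epsilon$ and large $L$, the lift would pass from one side of $T_0$ to the other. Then $T_0\subset\Sigma$, and $T_0$ would have tilt at most $\epsilon$ at a point of the lift, a contradiction. So the slope is less than $1$, and $T_0$ contains a graph over $D_{5r}(x)$.

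\emph{Step 5: the estimates.} The points of $\Sigma$ strictly below this graph form a lower part $G^*$ over $D_{5r}(x)$, contained in $\{t\leq3t_0/4\}$. Over $\gamma_x$, the graph stays weakly between the lifts from $q$ and $q'$. By (a),
\[
\Lambda/2\leq m_{G^*}\leq5\Lambda\qquad\text{on }\partial D_{r_1}(x)\cup\partial D_{r_2}(x).
\]
In our coordinates, consider the field $Y=y_1\partial_{y_1}+y_2\partial_{y_2}$. It is tangent to $H$. Up to $O(r)$, its covariant derivative is the orthogonal projection onto the leaves, so $\frac12\leq\Div_\Sigma Y\leq3$. Over either circle, the conormal component of $Y$ is $O(r)$ everywhere and is at least $cr$ where $\vartheta>0$. The first variation formula and \eqref{generic} give
\[
cr^2\Lambda\leq\Area\left(G^*|D_{r_1}(x)\right)\leq\Area\left(G^*|D_{r_2}(x)\right)\leq Cr^2\Lambda.
\]
Let $G=G^*|D_{r_1}(x)$. Then $\overline m_G\geq c\Lambda$ by \eqref{mult}, and $E(G)\leq C\Lambda$ by Lemma \ref{localGB} below. For small $r$, these bounds imply those in $\mathcal P(r)$.
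\end{proof}

\begin{lemma}\label{localGB}
Let $r$ be small, and let $G\subset\{t\leq3t_0/4\}$ be a union of components of $\Sigma|D_{3r}(x)$. Then
\[
\int_{G|D_{2r}(x)}|A|^2\leq Cr^{-2}\left(1+\Area(G)\right).
\]
\end{lemma}
\begin{proof}
Let $u(q)$ be the spherical distance from $x$ to $\pi(q)$. For almost every $\rho\in(2r,3r)$, the set $G_\rho=G\cap\{u\leq\rho\}$ is a compact surface of bounded genus with a finite number $j(\rho)$ of corners. By \eqref{tilt}, $\int j(\rho)\,d\rho\leq C$. The curvature $\kappa$ in $N$ of the curves $G\cap\{u=\rho\}$ satisfies
\[
1+\kappa\leq\frac{C(|A|+r^{-1})}{|\nabla^\Sigma u|}.
\]
A boundary component of $G_\rho$ has a corner, or is a component of $\partial\Sigma$, or is a closed curve in $\{u=\rho\}$. In the last case $\int(1+\kappa)\geq c$ along it, by Fenchel's theorem. This bounds $-\chi(G_\rho)$, and the Gauss--Bonnet theorem gives
\[
\int_{G_\rho}|A|^2\leq C\Big(1+\Area(G)+j(\rho)+\int_{G\cap\{u=\rho\}}(1+\kappa)\Big).
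\]
Let $\eta(\rho)=\min\{1,3-\rho/r\}$. Multiply by $-(\eta^2)'$ and integrate in $\rho$. The coarea formula yields
\[
\int_G\eta(u)^2|A|^2\leq Cr^{-2}(1+\Area(G))+Cr^{-1}\int_G\eta(u)|A|,
\]
and the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{areaest}]
Let $m_*$ and $e_*$ be the functions $m_G$ and $e_G$ for $G=\Sigma|\Sph^2$. By \eqref{GB}, \eqref{mult} and the Poincar\'e inequality,
\begin{align}\label{global}
\overline m_*\geq ca_n,\qquad\int_{\Sph^2}\left(e_*+|m_*-\overline m_*|\right)\leq Ca_n^{1/2}.
\end{align}
Hence, for large $n$, property $\mathcal P(a_n^{-1/p})$ holds with $G=\Sigma|D$ and no exceptional disks. Decrease $r_0$ so that $\ell$ disks of radius $4Lr_0$ cannot cover a curve of diameter $d$. Repeated use of Lemma \ref{step} gives $\mathcal P(r)$ for some $r\in[r_0^{3/2},r_0]$.

Some point of $\partial\Sigma_n\cap H_1$, on a curve of diameter at least $d$, lies outside the exceptional disks. Thus there is a lower part with $E\leq C(r_0)$ which contains a free boundary arc of definite diameter. By (F3), its curvature is bounded on a ball of fixed radius about some point of that arc. After passing to a subsequence, $\Sigma_n$ contains half-disks $\Delta_n$ which converge smoothly to a half-disk $\Delta$ orthogonal to $H_1$.

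Let $\gamma\subset H_1$ be a segment of small fixed length $\delta$ which crosses $\partial\Delta$ orthogonally at its midpoint. We use \eqref{global} and Lemma \ref{away}, and move $\gamma$ by a rotation much smaller than $\delta$. For large $n$ we can arrange that $\int_\gamma e_*\leq C_\delta a_n^{1/2}$, and that the points with $t<\delta$ over the initial point of $\gamma$ have total weight at least $ca_n$. As in (b), $\gamma$ lifts completely from one of these points. The lift stays in $\{t<2\delta\}$ and joins the two sides of $\Delta_n$, so it meets $\Delta_n$. At such a point the tilt of $\Sigma_n$ is both at most $\epsilon$ and close to $1$. This is a contradiction.
\end{proof}

\begin{thm}\label{compact}
Under the hypothesis of Proposition \ref{areaest}, a subsequence of $\Sigma_n$ converges smoothly, with multiplicity one, to a free boundary surface in $(N,g)$.
\end{thm}
\begin{proof}
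By Proposition \ref{areaest} and \eqref{GB}, we can apply (F3). The support of the limit is connected, because each $\Sigma_n$ is. Let $\Sigma'$ be the component of the limit surface that contains the limit curve in $S$. It has multiplicity one, since a second sheet would touch $S$ from inside. By Lemma \ref{barrier}, every other component is one of the $H_i$.

If any $H_i$ occurred, it would meet $\Sigma'$ by connectedness. By the maximum principle, it would do so along the free boundary, orthogonally. Two sheets of $\Sigma_n$ would then cross, contrary to embeddedness. So the limit is $\Sigma'$, which is embedded by the maximum principle. The regularity theorems of Allard \cite{A} and Gr\"uter--Jost \cite{GJ} show that the convergence is smooth everywhere.
\end{proof}

\begin{rmk}\normalfont
Lemma \ref{localGB} is a free boundary form of Ilmanen's local Gauss--Bonnet estimate \cite{I}. Placing a stable surface between two components is a device of \cite{MY,HM}, and it is central to the work of Colding and Minicozzi \cite{CM}. The new ingredient is the induction in Lemma \ref{step}. The exceptional disks are chosen afresh at each scale, so their number does not grow.
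\end{rmk}

\section{Construction of a compact piece}\label{sec5}
Let $\mathcal S$ be the space of connected, smoothly and properly embedded surfaces of genus zero in $N$ which meet each boundary sphere transversally in one curve, the curve in $S$ being a round circle. A \emph{side} of $\Sigma\in\mathcal S$ is a component $W$ of $N\setminus\Sigma$, and $W'$ denotes the other side. A function of $(\Sigma,W)$ is \emph{odd} if it changes sign when $W$ is replaced by $W'$. Odd functions are the sections of a real line bundle $\mathcal L$ over $\mathcal S$.

Fix an admissible metric $g$, and let $g_\lambda$, $\iota$ and $P$ be given by Proposition \ref{path}.

\begin{prop}\label{degree}
Let $\Phi_\lambda(\Sigma,W)\in\R^3$ be odd and continuous in all variables, with $\Phi_1(\iota\Sigma,\iota W)=\Phi_1(\Sigma,W)$. Suppose that, whenever $\Phi_\lambda(\Sigma,W)=0$, all curves $\Sigma\cap H_i$ have diameter at least a fixed $d>0$. Then $\Phi_0$ vanishes at some free boundary surface $\Sigma\in\mathcal S$ of $(N,g)$.
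\end{prop}
\begin{proof}
Let $\mathcal Z$ be the set of pairs $(\lambda,\Sigma)$ such that $\Sigma\in\mathcal S$ is a free boundary surface for $g_\lambda$ and $\Phi_\lambda=0$. Each such $\Sigma$ joins $S$ to $H$. By the monotonicity formula, it has a definite amount of area in a fixed compact subset of $N\setminus H$. Lemma \ref{away} then prevents the circle $\Sigma\cap S$ from shrinking to a point. By Theorem \ref{compact}, $\mathcal Z$ is compact.

We reduce the problem to finite dimensions. For $(\lambda,\Sigma)\in\mathcal Z$, consider the Jacobi operator with the Dirichlet condition on $\Sigma\cap S$ and the linearized orthogonality condition on $\Sigma\cap H$. This elliptic problem is self-adjoint. Since $\mathcal Z$ is compact, there is a finite-dimensional $\iota$-invariant space $\mathfrak X$ of smooth vector fields on $N$ whose normal parts span its cokernel at every point of $\mathcal Z$.

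Let $\mathcal Y$ be the set of $(\lambda,\Sigma,X)\in[0,1]\times\mathcal S\times\mathfrak X$ such that, for $g_\lambda$, the surface $\Sigma$ is orthogonal to $H$ and has mean curvature vector $X^\perp$. Write nearby surfaces as graphs along a transverse vector field tangent to $\partial N$. The implicit function theorem and elliptic regularity show that a neighbourhood of $\mathcal Z\times\{0\}$ in $\mathcal Y$ is a smooth manifold, on which $\lambda$ is a submersion. Round circles depend on three parameters, so the fibres $\mathcal Y_\lambda$ have dimension $3+\dim\mathfrak X$.

The pair $\sigma=(X,\Phi)$ is a continuous section of the bundle $\mathfrak X\oplus\mathcal L^{\oplus3}$, which has the same rank. Its zero set $\mathcal Z\times\{0\}$ is compact. Hence the number of zeros of a close transverse approximation to $\sigma|_{\mathcal Y_\lambda}$, counted near this set modulo $2$, is independent of the approximation and of $\lambda$. It suffices to show that this number is odd for $\lambda=1$.

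The involution $\iota$ acts on $\mathcal Y_1$ and on the bundle, and $\sigma$ is equivariant. After approximating and averaging, we may assume that $\Phi_1$ is smooth. Write $\mathfrak X=\mathfrak X^+\oplus\mathfrak X^-$ for the decomposition into invariant and anti-invariant fields. The fixed points of $\iota$ in $\mathcal Y_1$ are of two kinds.

Suppose first that $\iota$ preserves each side of $\Sigma$. Then the circle $\Sigma\cap S$ is orthogonal to the equator, and such circles depend on two parameters. The Jacobi operator has index zero on invariant functions, so these fixed points form a manifold of dimension $2+\dim\mathfrak X^+$. Along it, $\sigma$ takes values in the invariant subbundle, which has rank $3+\dim\mathfrak X^+$. A small equivariant perturbation therefore removes all zeros of this kind.

Suppose next that $\iota$ exchanges the sides of $\Sigma$. Then every fixed point of $\iota$ in $N$ lies on $\Sigma$, so $\Sigma=P$. The surface $P$ is totally geodesic and orthogonal to $H$, and invariant fields are tangent to it. Thus this part of the fixed set is an open subset of $\{P\}\times\mathfrak X^+$ containing $(P,0)$. On it $\Phi_1=0$, because $\Phi_1$ is both invariant and odd. Hence the only zero of $\sigma$ there is $(P,0)$. The differential of $\sigma$ at $(P,0)$ is an isomorphism between the invariant subspaces. The two anti-invariant subspaces have the same dimension $3+\dim\mathfrak X^-$. A small equivariant perturbation therefore makes this zero transverse.

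Away from the fixed set the action is free, and we achieve transversality in the quotient. The remaining zeros then come in pairs, so the total number is odd.
\end{proof}

\begin{thm}\label{piece}
Let $g$ be admissible, let $k\leq3$, and let $p_1,\dots,p_{3-k}\in N$. Then there is a free boundary surface $\Sigma\in\mathcal S$ which contains these points and bisects the area of every $H_i$.
\end{thm}
\begin{proof}
Choose paths $p_j(\lambda)$ with $p_j(0)=p_j$ and $p_j(1)\in P$. Apply Proposition \ref{degree} to the map with components
\[
\Area(H_i\cap W)-\Area(H_i\cap W'),\qquad \operatorname{dist}(p_j(\lambda),W)-\operatorname{dist}(p_j(\lambda),W'),
\]
all measured in $g_\lambda$. The diameter hypothesis holds because a curve of small diameter in $H_i$ bounds a disk of small area.
\end{proof}

\section{Proof of main theorem}\label{sec6}
We now send the outer boundary to infinity. The control of the end follows the argument of \cite[Section 2]{CK}, and Theorem \ref{compact} takes the place of the isoperimetric inequality used there.

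\begin{thm}\label{main}
Let $(M,g)$ be an asymptotically flat $3$-manifold with horizon boundary $H_1\cup\dots\cup H_k$, $1\leq k\leq3$, and let $p_1,\dots,p_{3-k}\in M$. There is a connected, complete, properly embedded minimal surface $\Sigma\subset M$ with the following properties:
\begin{enumerate}
\item $\partial\Sigma=\Sigma\cap\partial M$, and $\Sigma$ meets $\partial M$ orthogonally;
\item $\Sigma\cap H_i$ is one closed curve, which divides $H_i$ into two disks of equal area;
\item $\Sigma$ contains $p_1,\dots,p_{3-k}$;
\item $\Sigma$ has genus zero, one end and quadratic area growth, and its tangent cones at infinity are planes of multiplicity one; and
\item if the curvature of $g$ is $O(|x|^{-2-\tau})$ for some $\tau>0$, then $\Sigma$ has finite total curvature.
\end{enumerate}
\end{thm}
\begin{proof}
For large $R$, the metric is admissible on the compact region $N_R$ bounded by $\partial M$ and $\{|x|=R\}$. Let $\Sigma_R\subset N_R$ be given by Theorem \ref{piece}. Fix a large $\rho_0$, and put
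\[
a_R(\rho)=\Area\left(\Sigma_R\cap\{\rho_0\leq|x|\leq\rho\}\right),\qquad\theta_R(\rho)=\frac{a_R(\rho)}{\pi\rho^2}.
\]
We apply the first variation formula to $\nabla(|x|^2/2)$, whose tangential divergence is $2+o(1)$ as $|x|\to\infty$. The boundary term at $\rho_0$ is non-positive. With the coarea formula, this shows that $\rho^{-3/2}a_R(\rho)$ is non-decreasing. In particular $a_R(\sqrt R)=o(a_R(R))$. The outer boundary is a round circle, of length at most $(2\pi+o(1))R$, so the same formula gives
\begin{align}\label{ratio}
\theta_R(R)\leq1+o(1)\qquad\text{as }R\to\infty.
\end{align}
By Allard's theorem, there is $\epsilon_0>0$ such that a non-zero stationary integral $2$-varifold in $\R^3$ with density at infinity at most $1+\epsilon_0$ is a plane of multiplicity one.

Suppose that $\rho_n\to\infty$, that $R_n/\rho_n\to b\in(1,\infty]$, and that $\theta_{R_n}\leq1+\epsilon_0$ on $[\rho_n,R_n]$. A subsequence of $\rho_n^{-1}\Sigma_{R_n}$ converges to a stationary integral varifold in $\{0<|x|<b\}$. Its mass in $\{|x|<\rho\}$ is $O(\rho^{3/2})$ as $\rho\to0$, so it is stationary across the origin. Its support contains the origin, because $\Sigma_{R_n}$ is connected and meets $\partial M$. It is therefore a flat disk or plane of multiplicity one. This follows from \eqref{ratio} and the monotonicity formula if $b<\infty$, and from the choice of $\epsilon_0$ if $b=\infty$. In particular $\theta_{R_n}(\rho_n)\to1$, and the convergence is in $C^2$ away from the origin.

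Let $\rho_R\geq\rho_0$ be the least radius such that $\theta_R\leq1+\epsilon_0$ on $[\rho_R,R]$. If $\rho_R\to\infty$ along a sequence, then $\theta_R(\rho_R)=1+\epsilon_0$. This contradicts \eqref{ratio} if $R/\rho_R\to1$, and it contradicts the preceding paragraph otherwise. So $\rho_R$ is bounded, and that paragraph applies to every sequence $\rho_n\to\infty$ with $\rho_n\leq R_n/2$.

Hence there is $\rho_1$, independent of $R$, with the following property. For $\rho_1\leq\rho\leq R/2$, the part of $\rho^{-1}\Sigma_R$ in $\{\frac12\leq|x|\leq\frac32\}$ is a single graph over a plane through the origin. The $C^2$ norm of the graph is small, and it tends to zero as $\rho\to\infty$, uniformly in $R$.

Along a sequence $R\to\infty$, the surfaces $\Sigma_R$ thus converge smoothly on compact subsets of $\{|x|\geq\rho_1\}$ to an annular end. The surfaces $\Sigma_R\cap N_{\rho_1}$ are connected, have genus zero and $k+1$ boundary curves, and bisect each $H_i$. By Theorem \ref{compact}, a further subsequence converges smoothly in $N_{\rho_1}$ with multiplicity one. The limit $\Sigma$ satisfies (1)--(4).

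Under the hypothesis of (5), quadratic area growth makes the ambient curvature integrable on $\Sigma$. The total geodesic curvature of $\Sigma\cap\{|x|=\rho\}$ tends to $2\pi$. The Gauss equation and the Gauss--Bonnet theorem then give $\int_\Sigma|A|^2<\infty$.
\end{proof}

\begin{cor}\label{connected}
Let $(M,g)$ be asymptotically flat with connected horizon boundary $H$.
\begin{enumerate}
\item Every tangent vector of $M$ is tangent to a properly embedded free boundary minimal annulus which bisects $H$.
\item For every $\alpha\in(0,1)$, some properly embedded free boundary minimal annulus cuts off from $H$ a disk of area $\alpha\Area(H)$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), let $p_2$ tend to $p_1$ along the given direction as $R\to\infty$ in the proof above, and use the smooth convergence. For (2), let $v$ be the centre of the spherical cap $W\cap S$. It is an odd function of $(\Sigma,W)$. Apply Proposition \ref{degree} to
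\[
\Phi_\lambda=\left(v_1,\ v_2,\ \frac{\Area(H\cap W)-\Area(H\cap W')}{\Area(H)}-(1-\lambda)(2\alpha-1)v_3\right),
\]
with areas measured in $g_\lambda$. At a zero we have $v_3=\pm1$, so the diameter hypothesis holds. Then let $R\to\infty$ as before.
\end{proof}

The next corollary concerns doubled manifolds, of which the doubled Schwarzschild manifold is the model.

\begin{cor}
Let $(M,g)$ be as in Theorem \ref{main}, and suppose that its double $\widehat M$ across the horizon is smooth. Then any $3-k$ points of $\widehat M$ lie on a complete, properly embedded minimal surface without boundary which has genus $k-1$ and has one end in each end of $\widehat M$.
\end{cor}
\begin{proof}
Reflect the points into $M$, apply Theorem \ref{main}, and double the surface. The double is smooth because $\Sigma$ meets the horizon orthogonally.
\end{proof}

\begin{rmk}\normalfont
The restriction $k\leq3$ enters only in Theorem \ref{piece}. A planar end has three parameters, and each component of the horizon uses one. Our argument does not decide whether a horizon with four or more components always meets a properly embedded free boundary minimal surface.
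\end{rmk}

\begin{thebibliography}{99}
\bibitem{A} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972); \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975).
\bibitem{BM} E. Barbosa and D. Moya, \emph{Proper free-boundary minimal hypersurfaces with a rotational symmetry in the Schwarzschild space}, arXiv:2108.00693.
\bibitem{C} A. Carlotto, \emph{Rigidity of stable minimal hypersurfaces in asymptotically flat spaces}, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{CCE} A. Carlotto, O. Chodosh and M. Eichmair, \emph{Effective versions of the positive mass theorem}, Invent. Math. 206 (2016).
\bibitem{CaM} A. Carlotto and A. Mondino, \emph{A non-existence result for minimal catenoids in asymptotically flat spaces}, J. Lond. Math. Soc. 95 (2017).
\bibitem{CK} O. Chodosh and D. Ketover, \emph{Asymptotically flat three-manifolds contain minimal planes}, Adv. Math. 337 (2018).
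\bibitem{CLY} J. Choe, J. Lee and E. Yeon, \emph{Complete minimal surfaces of finite topology in the doubled Schwarzschild $3$-manifold}, arXiv:2307.04625.
\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a $3$-manifold III; Planar domains}, Ann. of Math. 160 (2004).
\bibitem{FL} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. 96 (2014).
\bibitem{G} M. Gromov, \emph{Plateau--Stein manifolds}, Cent. Eur. J. Math. 12 (2014).
\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
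\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{Duality of positive currents and plurisubharmonic functions in calibrated geometry}, Amer. J. Math. 131 (2009).
\bibitem{HW} O. Hershkovits and B. White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. 31 (2023).
\bibitem{HM} D. Hoffman and W. H. Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. 101 (1990).
\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).
\bibitem{I} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995).
\bibitem{MNS} D. Maximo, I. Nunes and G. Smith, \emph{Free boundary minimal annuli in convex three-manifolds}, J. Differential Geom. 106 (2017).
\bibitem{MR} L. Mazet and H. Rosenberg, \emph{Minimal planes in asymptotically flat three-manifolds}, J. Differential Geom. 120 (2022).
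\bibitem{MSY} W. H. Meeks III, L. Simon and S.-T. Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982).
\bibitem{MY} W. H. Meeks III and S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. 179 (1982).
\bibitem{Mo} R. Montezuma, \emph{On free boundary minimal surfaces in the Riemannian Schwarzschild manifold}, arXiv:1903.11214.
\bibitem{S} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. 103 (1983).
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).
\bibitem{W87} B. White, \emph{Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987).
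\bibitem{W89} B. White, \emph{New applications of mapping degrees to minimal surface theory}, J. Differential Geom. 29 (1989).
\bibitem{W00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).
\bibitem{W09} B. White, \emph{Which ambient spaces admit isoperimetric inequalities for submanifolds?}, J. Differential Geom. 83 (2009).
\bibitem{W16} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).
\end{thebibliography}

\end{document}
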